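# Non-integrable coupled Ising layers: spin exponents, weak universality and Möbius covariance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two planar Ising layers coupled by a weak finite-range interaction. The interaction is even in each layer, symmetric under their exchange and invariant under quarter turns, and is otherwise arbitrary. It is marginal, so the energy exponent depends on it. We construct the critical scaling limit in the plane of all mixed correlations of the spin, polarization, energy and crossover fields. The limit is Möbius covariant and coincides with that of an Ashkin–Teller model. The spin has dimension exactly $1/8$, and the dimension of the polarization is one quarter of that of the energy. The proof combines a fermionic multiscale expansion that allows spin insertions with the Ward identities of a holomorphic current. This current comes from no symmetry of the lattice model: its conservation is forced by power counting.

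## 1 Introduction

In this paper we study two planar Ising models coupled by a weak non-integrable interaction, and construct the critical scaling limit of all their spin and energy correlations. The problem belongs to the program, pursued in [AGG1, AGG2] and reviewed in [Gi], of proving conformal invariance for models that are not exactly solvable. For a single layer the perturbation is irrelevant, and the program is well advanced. The fermionic Renormalization Group (RG) gave the energy correlations in the plane [GGM] and in the cylinder [AGG1, AGG2], as well as the boundary spin correlations [CGG]. A recent preprint [O1] obtains the bulk spin correlations in smooth domains, by a real-space method in which the perturbation decays under rescaling.

With two layers, the product of the two energies is marginal, and the exponents depend on the details of the interaction. Universality should then take the weak form predicted in [KW, Su, En, Ka, KB]: the spin dimension stays equal to $1/8$, the polarization dimension is one quarter of the energy dimension, and the limit depends on one parameter only. Mastropietro [Ma1] constructed the energy exponents, and Benfatto, Falco and Mastropietro [BFM] proved the scaling relations among them. The spin and the polarization are non-local in the fermions, and their exponents are left open in [BFM, Remark 4] and [Ma2]. The Ashkin–Teller model itself can now be approached through the six-vertex height function [DKLM, ADHLM, O2], but the exact mapping behind that approach is destroyed by a generic perturbation.

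We now fix the setting. Two spin configurations $\sigma,\tau$ live on the faces of a square lattice, wrapped on a torus of side $\ell$. We view positions as complex numbers. The Gibbs weight is $e^{-\beta\mathcal H}$, with
$$
\mathcal H(\sigma,\tau)=-\sum_{\langle x,y\rangle}(\sigma_x\sigma_y+\tau_x\tau_y)-\lambda\sum_xV_x(\sigma,\tau).\tag{1.1}
$$
Here $V_x$ is the translate of a real function $V_0$ of finitely many spins. We assume that $V_0$ is invariant under $\sigma\to-\sigma$, under $\tau\to-\tau$, under $\sigma\leftrightarrow\tau$, and under rotation by $\pi/2$. No sign condition is imposed. The choice $V_x=\frac12\sum_{y\sim x}\sigma_x\sigma_y\tau_x\tau_y$ is the Ashkin–Teller model.

The *basic observables* are the spins $\sigma_x,\tau_x$, the polarization $P_x=\sigma_x\tau_x$, and the energy ($+$) and crossover ($-$) fields
$$
\varepsilon^\pm_x=\sum_{y\sim x}(\sigma_x\sigma_y\pm\tau_x\tau_y)-\text{its mean}.
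$$
We write $[z]$ for a face nearest to $z$.

**Theorem 1.1.** *Fix $V$ as above. There are $\lambda_0>0$ and analytic functions $\beta_c(\lambda)$, $\Delta_+(\lambda)$, with $\beta_c(0)=\frac12\log(1+\sqrt2)$ and $\Delta_+(0)=1$, such that the following holds for real $|\lambda|<\lambda_0$ and $\beta=\beta_c(\lambda)$. The torus measures converge as $\ell\to\infty$ to a state $\langle\cdot\rangle$. Assign to the basic observables the dimensions*
$$
\Delta_\sigma=\Delta_\tau=\frac18,\qquad\Delta_P=\frac{\Delta_+}4,\qquad\Delta_{\varepsilon^+}=\Delta_+,\qquad\Delta_{\varepsilon^-}=\frac1{\Delta_+}.\tag{1.2}
$$

1. *There are constants $Z_O>0$ and $c>0$ such that, for all $n$ and all basic observables $O_1,\dots,O_n$,*
$$
\Big(\prod_i\frac{R^{\Delta_{O_i}}}{Z_{O_i}}\Big)\big\langle O_1([Rx_1])\cdots O_n([Rx_n])\big\rangle=\Gamma_{O_1\cdots O_n}(x_1,\dots,x_n)+O(R^{-c})
$$
*as $R\to\infty$, locally uniformly in distinct points $x_i$. The functions $\Gamma$ are continuous, and $\Gamma_{OO}(x,y)=|x-y|^{-2\Delta_O}$.*

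2. *For every Möbius map $f$ that is finite at the $x_i$,*
$$
\Gamma(x_1,\dots,x_n)=\Gamma(f(x_1),\dots,f(x_n))\prod_i|f'(x_i)|^{\Delta_{O_i}}.
$$

3. *There is a coupling $U=U(V,\lambda)$ such that all the dimensions and all the functions $\Gamma$ coincide with those of the Ashkin–Teller model at coupling $U$.*

For the Ashkin–Teller model $\Delta_+'(0)\ne0$ [Ma1], so item 3 says that the limit depends on $(V,\lambda)$ only through $\Delta_+$. The last relation in (1.2) is deduced from item 3 and [BFM]. The other statements use exact information on the nearest-neighbor Ising model only. We do not treat domains with boundary or temperatures other than $\beta_c$.

The proof has three ingredients:

1. a multiscale expansion that allows any number of spin insertions and yields operator product expansions (Sections 2–4);
2. a current that is holomorphic at large distances, whose conserved charges keep the marginal coupling bounded (Section 5);
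3. a stress tensor built from this current, whose Ward identities give the limit and the exponents (Section 6).

We describe them in a little more detail.

**Sections 2–4: the expansion.** A spin insertion is a branch point for the fermions. Away from the insertions we use a finite-range decomposition by polynomials, in the spirit of [Ba]. Near an insertion we use the equation of motion to push the fields outwards. Local operators are then classified by the solutions of the Dirac equation, with or without branching. A comparable averaging near the insertions is performed in [O1] on the spin variables.

**Section 5: the current.** Let $J=\psi^1\psi^2$ be the product of the holomorphic fermions of the two layers. No operator of dimension two has the symmetries of $\bar\partial J$, and this forces $\bar\partial J$ to be irrelevant. The argument is a rigorous lattice version of Zamolodchikov's counting argument [Za]. It replaces the comparison with a reference model by which [BM, BFM] control the beta function.

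**Section 6: Ward identities.** We carry out Sugawara's construction [Sug, KZ] on the lattice, with power-law errors. The weight $1/16$ of the spin appears as in orbifold field theory [DFMS], because $J$ changes sign around it.

## 2 The nearest-neighbor model

### 2.1 Grassmann variables and twists

We use the low-temperature expansion. In each layer, $n_e\in\{0,1\}$ indicates whether the edge $e$ separates opposite spins. Put $t=e^{-2\beta}$ and $t_c=\sqrt2-1$. To each vertex $v$ attach Grassmann variables $\Phi_{v,a}$, $a=0,1,2,3$, extended by $\Phi_{v,a+4}=-\Phi_{v,a}$. Let
$$
E_e=\Phi_{v,a}\Phi_{v+i^a,a+2}\ \text{ for }e=\{v,v+i^a\},\qquad S_0=\sum_v\sum_{0\le a<a'\le3}\Phi_{v,a}\Phi_{v,a'},
$$
and define $A$ by $\frac12(\Phi,A\Phi)=S_0+t_c\sum_eE_e$. With $(\Phi_0,\dots,\Phi_3)=(\bar H,-\bar V,H,-V)$, this is the action of [AGG1, Section 2.1].

On a planar subgraph, $\int e^{S_0}\prod_{e\in\gamma}E_e$ is the indicator that $\gamma$ is an even subgraph. On the torus, the indicator that $\gamma$ is the contour set of a spin configuration is the average of four such integrals, with periodic or antiperiodic boundary conditions [CCK].

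A product of spins equals $\prod(1-2n_e)$ over the edges crossed by dual paths, or *cuts*, that join the spins in pairs or to the boundary. Inserting it amounts to replacing $E_e$ by $-E_e$ on these edges. We call the positions of the spins *twist points*. Moving a cut is a gauge transformation, so twists can be gauged away in any disc that contains no twist point. From now on $A$ is the direct sum over the two layers, twisted when appropriate, and
$$
\omega(F)=\int F\,e^{(\Phi,A\Phi)/2}.
$$

The symmetries we use are translations, the parity $\Phi\to-\Phi$ in each layer, the exchange of the layers, and the quarter turn $\Phi_{v,a}\to-\Phi_{iv,a+1}$. A quarter turn about a twist point is followed by a gauge transformation. An object has *spin* $s$ (mod 4) if the quarter turn about its position multiplies it by $i^s$.

In one untwisted layer,
$$
(Au)_{v,a}=u_{v,a+1}+u_{v,a+2}+u_{v,a+3}+t_cu_{v+i^a,a+2}.
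$$
The determinant of the symbol is a nonzero multiple of $2-\cos k_1-\cos k_2$. Hence solutions of $Au=0$ have discrete harmonic entries. At $k=0$ the kernel is spanned by $b=(e^{-3\pi ia/4})_a$ and $\bar b$. On this kernel $A$ is, to first order, the Dirac operator $b\varphi\mapsto it_c\,\bar b\,\bar\partial\varphi$.

Let $\psi=\frac14\sum_a\bar b_a\Phi_{v,a}$, averaged over the four corners of a face, and let $\bar\psi$ be its conjugate. They have spin $\pm\frac12$. The full-plane propagator $g=-A^{-1}$ satisfies, for some $c_\psi\neq0$,
$$
\langle\psi(z)\psi(0)\rangle_0=c_\psi/z+O(|z|^{-2}),\qquad\langle\psi(z)\bar\psi(0)\rangle_0=O(|z|^{-2}).\tag{2.1}
$$
We write $\psi^1,\psi^2$ for the two layers and set $J=\psi^1\psi^2$. On the lattice, $\partial$ and $\bar\partial$ are defined by symmetric differences.

### 2.2 Bounds on the propagators

For each large $r$ fix an even polynomial $p_r=p_r(A)$ of range less than $r/2$, with $p_r(0)=1$ and $|p_r(iE)|\le C(1+r|E|)^{-10}$ on the spectrum. A power of the Fejér kernel will do. Then $\|A^{-1}(1-p_r)\|\le Cr$. If $f$ is a unit vector supported at one vertex, Fourier transformation gives
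$$
\|\nabla^np_rf\|_2\le Cr^{-1-n}\ \ (n\le3),\qquad\|p_rf\|_2\le Cr^{-2}\ \text{ if }f\perp b,\bar b.\tag{2.2}
$$

Near a twist point we rely on the following known result.

**Proposition 2.1** ([CCK, CHI2]). *Let $A_\Omega$ be the matrix of one layer, restricted to a disc $\Omega$ of radius $\rho$ and twisted at $x_1,\dots,x_n$, with $n\ge0$. The ratio of its Pfaffian to the untwisted one is $\langle\sigma_{x_1}\cdots\sigma_{x_n}\rangle^+_\Omega>0$.*

*(a) Suppose that the $x_i/\rho$ stay away from each other and from the boundary. Then this ratio is $O(\rho^{-n/8})$. Moreover $\rho A_\Omega^{-1}(\rho z,\rho w)$ converges as $\rho\to\infty$, locally uniformly for distinct interior points $z,w$ away from the twist points.*

*(b) Suppose that $n=0$, or that $n=1$ with the twist at the center. For $|w|<|z|$ the limit has a Laurent expansion $\sum_me_m(z)\otimes\phi_m(w)$ with linearly independent $e_m$. Here $m\in\mathbb Z+\frac12$ if $n=0$, and $m\in\mathbb Z$ if $n=1$. The modes are*
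$$
\phi_m=w^{m-1/2}\,b\quad(m>0),\qquad\phi_{-m}=\overline{\phi_m},\qquad\phi_0=\operatorname{Re}(\alpha w^{-1/2}b),
$$
*with a constant $\alpha\ne0$.*

The Pfaffian identity, and the identification of $A_\Omega^{-1}$ with spin-disorder correlations, are in [CCK, Sections 1 and 3]. The convergence is in [CHI2, Theorems 1.2 and 1.3, and the comments following them]. Item (b) is read from the fusion rules and explicit formulas of [CHI2]. There is only one mode $\phi_0$ because both chiral fermions fuse with a spin into the same disorder field.

In a local gauge, $A_\Omega^{-1}+g$ solves $Au=0$ in each variable. By (a) and interior estimates for harmonic functions, it is $O(1/\rho)$ and smooth on scale $\rho$, also near the diagonal.

We use three more consequences of the exact solution in the plane [MW, CHI1, CHI2].

- The two-point function of each basic observable $O$ is positive and of order $|x|^{-2\Delta_O^0}$ at large distances. Here $\Delta^0_O$ is $1/8$ for the spins, $1/4$ for $P$, and $1$ for $\varepsilon^\pm$.
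- The scaling limit of $\langle PP\varepsilon^+\rangle_0$ is not zero.
- The scaling limit of $\langle O(x)O(y)J(z)J(w)\rangle_0$ is not invariant under a common translation of $z$ and $w$. For $\varepsilon^\pm$ this follows from Wick's rule. For $\sigma,\tau,P$ it follows because a twist at $x,y$ multiplies $c_\psi/(z-w)$ by $\frac12(\xi^{1/2}+\xi^{-1/2})$, where $\xi=\frac{(z-x)(w-y)}{(z-y)(w-x)}$.

Finally, let $\theta$ label the sixteen boundary conditions of the two untwisted layers on the torus, and put $\mathcal Z_0=\sum_\theta\omega_\theta(1)$. Writing $\Phi(f)=\sum f_{v,a}\Phi_{v,a}$, we have
$$
|\omega_\theta(\Phi(f_1)\cdots\Phi(f_n))|\le C\mathcal Z_0\prod_iC\ell^{1/2}\|f_i\|_2.\tag{2.3}
$$
Indeed, all the $\omega_\theta(1)$ are non-negative and the nonzero eigenvalues of $A$ have modulus at least $c/\ell$, so Hadamard's inequality applies. A doubly periodic layer has two zero modes. The Pfaffian of its remaining modes is at most $C\ell$ times the doubly antiperiodic one [FF].

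## 3 Grassmann representation of the correlations

### 3.1 Sources and potentials

Fix a length scale $r$ and a large weight $\mathfrak h$. A *leg* with center $y$ is a function $f$ in one layer, supported in the disc $B(y,r)$, with $\|f\|_2\le r^{-1/2}$. Except at the lattice scale $r=1$, legs must vanish within distance $r$ of the twist points.

A *source* is a Grassmann series $F$ together with a finite set of *roots*, which contains the twist points. Its norm is
$$
\|F\|=\inf\sum|c|\,\mathfrak h^ne^{10\,\mathsf d/r}.\tag{3.1}
$$
The infimum is over representations $F=\sum c\,\Phi(f_1)\cdots\Phi(f_n)$ by legs, and $\mathsf d$ is the length of the shortest network connecting each center to some root. The *weak norm* is defined in the same way with $(\mathfrak h/2)^ne^{\mathsf d/r}$. Both norms are submultiplicative. When a source represents spin insertions, we include in its norm one factor $r^{-1/8}$ for each inserted $\sigma$ or $\tau$.

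A *potential* is the sum $H$ of all translates of a source $F$ rooted at one vertex. It is taken modulo constants and is required to have all the symmetries of Section 2.1. Its norm is $r^2\inf\|F\|$.

There is a linear and symmetric choice of the density $F$ at $v$ that is optimal up to a constant: multiply the antisymmetric kernels of $H$, in their first argument, by the uniform probability on $B(v,r)$. On the torus, or in the presence of twists, $H$ denotes the sum of these densities with their legs cut off to the disc about $v$ of radius $\min\{\operatorname{dist}(v,\text{twists})-r,\ \ell/4\}$. Each density is written in a gauge without cuts in its disc.

### 3.2 The bare potential

An *operator* at $x$ is a fixed twist ($1$, $\sigma_x$, $\tau_x$ or $P_x$) times a linear combination of products of a local function of the $n_e$ and a polynomial in $\Phi$. The polynomial is inserted directly in the Grassmann integral. Operators containing $\Phi$, such as $J$, are auxiliary.

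**Lemma 3.1.** *Take $r=1$ and any weight $\mathfrak h$. For small complex $\lambda$ and $t-t_c$, and every product $X$ of operators,*
$$
\langle X\rangle_\ell=\frac{\sum_\theta\omega_\theta(F_Xe^H)}{\sum_\theta\omega_\theta(F_1e^H)}.
$$
*The numerator is twisted as in $X$. The potential $H=(t-t_c)\sum E_e+O(\lambda)$ and the sources $F_X$ are analytic in the parameters. The sources differ from their full-plane versions by $O(e^{-c\ell})$. If $X=X'X''$ with the two groups of points at distance $D$, then $F_X=F_{X'}F_{X''}+O(e^{-cD})$.*

*Proof.* We follow [GGM, Proposition 1]. Since $V$ is even in each layer, it is a function of the $n_e$. Extend it to all $n$, keeping it local and symmetric. Given a function $f(n)$, let $\hat f$ be its multilinear expansion with $n_e$ replaced by $tE_e$. Because $E_e^2=0$,
$$
\sum_nf(n)\prod_e(tE_e)^{n_e}=e^{t\sum E_e}\hat f.
$$
The map $f\mapsto\hat f$ is multiplicative on functions with disjoint supports.

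Write the interaction weight as $\prod_x(1+(e^{\beta\lambda V_x}-1))$, expand, and group overlapping factors. Its image is the partition function of a hard-core polymer gas, whose activities commute and are exponentially small in the size of the polymer. The cluster expansion [KP] gives its logarithm, hence $H$. The same expansion, with polymers containing the inserted functions, gives $F_X$. We include in $F_X$ the exponential of the terms removed by the cutoff of Section 3.1. Clusters that join distant points or feel the size of the torus are long, which gives the last two assertions. ∎

## 4 The renormalized expansion

The constants are chosen in this order: a small absolute exponent $\eta$, a large scale ratio $L$, a large weight $\mathfrak h$, a large initial scale $r_0$, a small radius $\delta_0$, and finally $\lambda_0$. We put $r_j=L^jr_0$. In Sections 4.1–4.3, $C$ is absolute, $C_L$ depends only on $L$, and $O(\cdot)$ may depend on $L,\mathfrak h,r_0$. Later, constants may also depend on these and on the number and macroscopic position of the points.

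### 4.1 Integration of one scale

**Lemma 4.1.** *Let $W$ be any matrix. Put $\Pi=1-AW$ and $\mathsf C(f,f')=Wf\cdot f'-\Pi f\cdot Wf'$. Then $\omega(F)=\omega(\Pi E_{\mathsf C}F)$. Here $E_{\mathsf C}$ is the Grassmann convolution with covariance $\mathsf C$, and $\Pi$ replaces each $\Phi(f)$ by $\Phi(\Pi f)$.*

*Proof.* If $A$ is invertible and $g=-A^{-1}$, then $g(f,f')=g(\Pi f,\Pi f')+\mathsf C(f,f')$, and the claim is the addition formula for Gaussian integrals. The general case follows by continuity. ∎

Let $r=r_j$ and $r'=Lr$. A step from $r$ to $r'$ depends on a set of roots called *marks*. They are at mutual distance at least $30r'$ and include all twist points. The step has two parts.

*(a) Field rescaling.* Change variables $\Phi\to(1+M)\Phi$, with $M=p_r\mathbf 1Zp_r$. Here $\mathbf 1$ restricts to vertices farther than $3r$ from the twist points, and $Z$ multiplies $b,\bar b$ by numbers $z_+,z_-$ and annihilates their orthogonal complement. To first order this adds $\mathrm{Kin}=(\Phi,AM\Phi)$ to the potential. We choose $z_\pm$, linearly in $H$, so that the coefficients of $\psi\bar\partial\psi$ and $\bar\psi\partial\bar\psi$ in the gradient expansion of $H+\mathrm{Kin}$ vanish. Then $\|\mathrm{Kin}\|\le C\|H\|$ by (2.2).

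*(b) Integration.* Apply Lemma 4.1 with the following $W$. If $f$ is supported farther than $2r'$ from the marks, let $Wf=A^{-1}(1-p_{r'})f$. If $f$ is supported within $2r'$ of a mark $x$, let $Wf=\chi A_\Omega^{-1}f$. Here $\Omega=B(x,10r')$, and $\chi$ is smooth and radial, equal to $1$ on $B(x,3r')$ and to $0$ outside $B(x,4r')$. In the two cases,
$$
\Pi f=p_{r'}f,\qquad\Pi f=-[A,\chi]A_\Omega^{-1}f.
$$
Both vanish within distance $r'$ of the twist points. By Proposition 2.1, $\mathsf C$ has range $Cr'$, and its operator norm on the span of the legs is at most $C_Lr$.

In the first case, (2.2) shows that $\Pi$ maps a leg to $CL^{-1/2}$ times a leg of scale $r'$. In the second case, let $f$ be a leg at distance $d$ from $x$, and define its moments $\mu_m(f)=r^{-|m|}f\cdot\phi_m$. For $r_0$ large, Proposition 2.1(b) gives
$$
\Pi f=\sum_{|m|<3}L^{-|m|}\mu_m(f)\,e'_m+\text{remainder}.\tag{4.1}
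$$
Each $e_m'$ is a bounded combination of legs of scale $r'$, independent of $f$. In units of such legs, the remainder is at most $CL^{-3}(1+d/r)^3$. If only the term $m=0$ is removed, what is left is at most $CL^{-1/2}$, uniformly in $d\le 2r'$. Also $|\mu_0(f)|\le C$.

By antisymmetry, each $e_0'$ occurs at most once in a monomial. So, with one mark, $\Pi$ multiplies a monomial with $n$ legs by at most
$$
Cn^2(CL^{-1/2})^{n-2}.\tag{4.2}
$$
A similar bound holds with several marks.

**Lemma 4.2.** *For $\|H\|\le\delta_0$, the step gives an identity*
$$
\omega(Fe^H)=\kappa\,\omega\big((\mathcal TF)\,e^{\mathcal RH}\big),
$$
*where $\kappa\neq0$ does not depend on $F$, the twists, the marks or $\theta$. The maps $\mathcal R$ and $\mathcal T$ are analytic in $H$ and respect the symmetries. Moreover:*

1. *$\mathcal RH=\Pi E_{\mathsf C}(H+\mathrm{Kin})+O(\|H\|^2)$, computed in the plane without marks.*
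2. *$\mathcal T$ is linear and bounded from the weak norm at scale $r$ to the norm at scale $r'$, and $\mathcal T=\Pi E_{\mathsf C}+O(\|H\|)$. In the plane without marks, $\mathcal T1=1$.*
3. *If the roots of $F_1$ and $F_2$ are at distance $D$, then*
$$
\|\mathcal T(F_1F_2)-\mathcal T_1F_1\cdot\mathcal T_2F_2\|\le O(e^{-cD/r})\,\|F_1\|\,\|F_2\|,\tag{4.3}
$$
*where $\mathcal T_i$ uses only the marks and twists of $F_i$. For $r'\le\ell/100$, the torus and plane versions of $\mathcal T$ differ by $O(e^{-c\ell/r})$.*

*The radius $\delta_0$ is independent of the number of marks.*

*Proof.* Part (a) multiplies the weight of each leg by $1+O(\|H\|)$. The logarithm of its Jacobian is a convergent sum of local traces of powers of $M$.

For part (b), expand $\log E_{\mathsf C}e^H$ and $E_{\mathsf C}(Fe^H)/E_{\mathsf C}e^H$ in truncated expectations. By the Battle–Brydges–Federbush–Kennedy formula [AGG1, Section 4], each of these is a sum over spanning trees of products of entries of $\mathsf C$, times a Pfaffian.

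Entries of $\mathsf C$ between legs are at most $C_L$. The Gram–Hadamard inequality bounds the Pfaffian by $C_L^{1/2}$ per contracted leg, which is small compared with $\mathfrak h$. Since $\mathsf C$ has finite range, the monomials of $H$ that can be attached to a given leg have total weight $O(\|H\|)$. The usual count of trees [GM] therefore gives convergence with the weights $(\mathfrak h/4)^ne^{\mathsf d/r}$, where $\mathsf d$ is now the length of the whole tree with its monomials.

Now apply $\Pi$. By (4.2) the weight $\mathfrak h$ is restored. At scale $r'$ only $e^{10\mathsf d/r'}$ is needed, so a factor $e^{-\mathsf d/2r}$ is left over.

Let $\mathcal RH$ be the non-constant part of $\Pi\log E_{\mathsf C}e^H$ in the plane without marks. Let $\log\kappa$ be the volume times the constant part per site, Jacobian included. In the actual geometry, let $K$ be the difference between the same quantity and $\mathcal RH+\log\kappa$. Define
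$$
\mathcal TF=e^K\,\Pi\,\frac{E_{\mathsf C}(Fe^H)}{E_{\mathsf C}e^H},
$$
with $F$ and $H$ as modified by part (a).

A tree cancels in $K$ if its length plus $Cr'$ is small compared with $\ell$ and with its distance from the marks. Any other tree can be joined to the roots at a cost of a constant times its length, plus $Cr'$. The leftover decay thus gives $\|K\|=O(\|H\|)$. It also gives item 3, because every term in those differences has a network of length at least $cD$, or $c\ell$. In (4.3) we discard the legs of $F_i$ farther than $D/3$ from its roots, at the same exponential cost. ∎

The passage from the lattice scale to $r_0$ is one more step of type (b). Its constants depend on $r_0$, and they are absorbed by taking a large weight in Lemma 3.1. We call the resulting potential $H_0$, and set $H_{j+1}=\mathcal RH_j$.

### 4.2 The flow of the potential

Since $1/|k|$ is integrable, $g$ has an absolute Gram bound on legs. We may therefore write $H$ as the Wick ordering, with respect to $g$, of a potential $\tilde H$. Let $\nu(H)$ be $\mathfrak h^2r$ times the zero-momentum coefficient of $i\sum_\alpha\psi^\alpha\bar\psi^\alpha$ in $\tilde H$. Let $u(H)$ be $\mathfrak h^4$ times that of $\psi^1\psi^2\bar\psi^1\bar\psi^2$. These functionals are bounded, and real on real potentials.

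Subtracting from $H$ the corresponding Wick monomials in the field $p_r\Phi$ defines $H^\perp$, on which $\nu=u=0$.

**Lemma 4.3.** *For $\|H_j\|\le\delta_0$,*
$$
\nu_{j+1}=L\nu_j+O(\|H_j\|^2),\qquad u_{j+1}=u_j+O(\|H_j\|^2),
$$
$$
H_{j+1}^\perp=\mathcal M_jH_j^\perp+\mathcal M_j'(\nu_j,u_j)+O(\|H_j\|^2),
$$
*where $\mathcal M_j,\mathcal M'_j$ are linear and uniformly bounded, $\|\mathcal M_j\|\le\frac12$, and the remainders are analytic.*

*Proof.* On Wick-ordered polynomials, $\Pi E_{\mathsf C}$ simply replaces each leg $f$ by $p_{r'}f$. This preserves the zero-momentum coefficients of $\psi,\bar\psi$. Since also $\nu(\mathrm{Kin})=u(\mathrm{Kin})=0$, the first line follows.

Passing from $r$ to $r'$ multiplies the norm of a potential by $L^2$, and each leg by $CL^{-1/2}$. So terms with at least six legs contract by $C/L$.

In the other terms, Taylor expand each $p_{r'}f$ about the root. By (2.2), each derivative, and each component orthogonal to $b,\bar b$, gains another factor $1/L$. By the symmetries, the only terms that do not contract by $C/L$ are the mass, the quartic monomial, and the two kinetic terms. The kinetic terms are cancelled by $\mathrm{Kin}$.

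Finally, all contractions by $\mathsf C$ or $g$ contribute at most $C_L\mathfrak h^{-2}\|H\|$. Hence $\|\mathcal M_j\|\le C/L+C_L\mathfrak h^{-2}\le\frac12$. ∎

### 4.3 The flow of a source with one mark

Consider sources with a single root $x$, which is marked. A *monomial* $\mathfrak m$ is a choice, in each layer, of a finite set of mode indices. They are integers if the layer is twisted at $x$, and half-integers otherwise. The *dimension* of $\mathfrak m$ is $\sum|m|$, plus $1/8$ for each twisted layer. Its spin is $\sum m$.

Let $\mu_{\mathfrak m}(F)$ be the evaluation of the kernel of $F$ on the modes of $\mathfrak m$, normalized as in (4.1) and (3.1). These functionals are bounded.

A *class* is specified by the twist, the two parities, the spin and, when the twist is symmetric, the behavior under exchange. Listing monomials gives the following table.

| twisted layers | parities | spin | exchange | dimensions |
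|---|---|---|---|---|
| none | odd, odd | $0$ | odd | $1,\ 3$ |
| none | odd, odd | $1$ | odd | $1,\ 2$ |
| none | odd, even | $\pm\frac12$ | | $\frac12,\ \frac32$ |
| none | even, even | $0$ | even | $0,\ 1,\ 2$ |
| none | even, even | $0$ | odd | $1,\ 2$ |
| none | even, even | $\pm1$ | even or odd | $2,\ 3$ |
| none | even, even | $2$ | even or odd | $2$ |
| one | even, even | $0$ | | $\frac18,\ \frac98$ |
| one | even, even | $\pm1$ | | $\frac98,\ \frac{17}8$ |
| both | even, even | $0$ | even | $\frac14,\ \frac54$ |
| both | even, even | $\pm1$ | even | $\frac54,\ \frac94$ |

In each class, every entry but the last is the dimension of exactly one monomial, symmetrized under exchange if needed. All other monomials have dimension at least the last entry. The twisted even classes of spin $2$ start no lower than those of spin $\pm1$.

The first row is the crucial one. A monomial of dimension two that is odd in both layers has indices $\pm\frac12$ and $\pm\frac32$, so its spin is $\pm1$ or $\pm2$, never $0$.

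From now on $\mathbf H=(H_j)_{j\ge0}$ is any sequence of potentials with $\|H_j\|\le\delta_0$, not necessarily a trajectory of $\mathcal R$. A finite trajectory is extended by zero. A source evolves by $F_{j+1}=\mathcal T(H_j)F_j$.

**Proposition 4.4.** *Fix a class and a half-integer offset $d\le3$ from the dimension of its twist; we also write $d$ for the resulting dimension. There are invariant closed subspaces of sources, said to have order at least $d$, whose codimension is the number of monomials of dimension less than $d$. On them,*
$$
\|F_i\|\le O(1)\,(r_j/r_i)^{d-\eta}\,\|F_j\|\qquad(i\ge j).
$$
*Suppose that just one monomial $\mathfrak m$ has dimension $d$, and that $F$ has order at least $d$ but not higher ("exact order $d$"). Put $\zeta_j=\mu_{\mathfrak m}(F_j)$. Then for large $j$ we have $\|F_j\|\asymp|\zeta_j|$, and $|\zeta_{j+1}/\zeta_j|$ lies between $L^{-d-\eta}$ and $L^{-d+\eta}$. The subspaces and $F_j/\zeta_j$ depend analytically on $\mathbf H$. For some $\vartheta<1$ and nearby data $\mathbf H',F_0'$,*
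$$
\Big\|\frac{F_j}{\zeta_j}-\frac{F_j'}{\zeta_j'}\Big\|\le O(1)\Big(\sum_i\vartheta^{|i-j|}\|H_i-H_i'\|+\vartheta^j\|F_0-F_0'\|\Big).\tag{4.4}
$$

*Proof.* We leave out the twist factors in the norm, which only shift all dimensions. We claim that, for $\Delta(\mathfrak m)<3$,
$$
\mu_{\mathfrak m}(\mathcal TF)=L^{-\Delta(\mathfrak m)}\mu_{\mathfrak m}(F)+\text{error},\qquad|\text{error}|\le L^{-10}\|F\|,
$$
$$
\|\mathcal TF\|\le C\sum_{\Delta(\mathfrak m)<3}L^{-\Delta(\mathfrak m)}|\mu_{\mathfrak m}(F)|+CL^{-3}\|F\|.\tag{4.5}
$$

We may replace $\mathcal T$ by $\Pi$, since the difference is at most $C_L\mathfrak h^{-2}+O(\delta_0)$. Terms with a leg outside $B(x,2r')$ gain $e^{-L}$ from the weight. Terms with at least eight legs gain $CL^{-3}$ by (4.2). In the remaining terms we insert (4.1), and the weight absorbs the powers of $d/r$. This proves the second line of (4.5).

For the first line, note that $\Pi f\cdot\varphi=f\cdot\varphi$ whenever $A\varphi=0$ on the support of $\chi$. By Proposition 2.1(b) in a larger disc, each $\phi_m$ is a limit of such exact solutions. So the error tends to zero as $r_0\to\infty$.

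Now split a source into its moments of dimension less than $d$ and a part on which these moments vanish. By (4.5), $\mathcal T$ is block triangular up to an entry of size $L^{-10}$. The block on the moments is diagonal up to the same error, and its inverse has norm at most $2L^{d-1/2}$. The other diagonal block has norm at most $CL^{-d}$.

The backward graph transform is therefore a contraction. Its fixed point is the required subspace, a graph over the second part, on which $\mathcal T$ has norm at most $CL^{-d}\le L^{-d+\eta}$. Within this subspace, the forward graph transform contracts the directions with $\mu_{\mathfrak m}\ne0$, and $\mu_{\mathfrak m}$ is multiplied at each step by approximately $L^{-d}$. Both contractions are uniform and analytic in $H_j$, which gives analyticity and (4.4). ∎

For an operator $O$ of exact order, define its *size* by $|O|_r=|\zeta_j|$ for $r_j\le r<r_{j+1}$. For other operators, $|O|_r$ denotes any upper bound on $\|F_j\|$ that changes by a bounded factor at each step.

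At $\mathbf H=0$, the source of a twist is $1$ at all scales. A Wick polynomial remains one, with its legs replaced by $\Pi f$ for the last step, because $\Pi$ annihilates the terms $A(\chi\varphi)$ subtracted in the earlier steps. So the basic observables, $\psi^\alpha$, $\bar\psi^\alpha$, $J$ and
$$
O'=\psi^1\bar\psi^2-\psi^2\bar\psi^1
$$
have free sizes at most $Cr^{-\Delta^0}$, where $\Delta^0$ is their free dimension. Their free two-point functions show that this bound is sharp. By continuity they have exact order $\Delta^0$ whenever $\delta_0$ and $\lambda$ are small. For $\varepsilon^+$ one must first remove the component along the operator $1$; on an infinite trajectory this is the subtraction of its mean.

### 4.4 Bounds on the correlation functions

Consider a product $X$ of operators at distinct points. We always assume that its twist points are at mutually comparable distances and are even in number in each layer. The marks are chosen as follows.

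At step $j$, group the points into clusters by joining those at distance less than $100r_{j+1}$. Mark each cluster at its twist points, or at its first point if it has none. When two twist points first come within $30r_{j+1}$, remove all the twists by Lemma A.1 of Appendix A, at a bounded cost. Once $r_j$ exceeds the diameter $R$ of the configuration, use no marks.

Without marks we have $\mathcal T1=1$, while even sources with no constant term contract by $L^{-1/2}$. So the source converges geometrically to a constant, which we call $\langle X\rangle^{\mathbf H}$.

Suppose now that $H_0,\dots,H_N$ is a trajectory, and let $r_N\le\ell/100<r_{N+1}$. At the last scale, (2.3) shows that the denominator in Lemma 3.1 is $\mathcal Z_0(1+O(\delta_0))$ times the constants $\kappa$. It also shows that the expectation of a source is bounded by a constant times its norm. Comparing the torus and the plane at scale $\sqrt{R\ell}$ by Lemma 4.2(3), we get
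$$
\langle X\rangle_\ell=\langle X\rangle^{\mathbf H}+O\big((R/\ell)^c\big)\,\|\text{source of }X\text{ at scale }R\|.\tag{4.6}
$$
In particular, an infinite trajectory has a thermodynamic limit.

A *field of radius $a$* at $x$ is a linear combination of products of operators, or of smaller fields, located in $B(x,a)$. It contains no twist point, one twist point at $x$, or all the twist points.

**Proposition 4.5.** *The following bounds hold for $\langle\cdot\rangle^{\mathbf H}$ and, along a trajectory, for $\langle\cdot\rangle_\ell$ with $\ell$ much larger than the diameter of $X$.*

*(a) Let $\rho$ increase, and group the points $y_i$ by the connected components of $\bigcup_iB(y_i,\rho)$. To a point that stays alone until $\rho=b$, associate the factor $|O_i|_b$. To a component with several points that exists for $a<\rho<b<\infty$, associate $(a/b)^{\Delta-\eta}$, where $\Delta$ is the lowest dimension compatible with its twists and parities. Then $|\langle X\rangle|$ is at most a constant times the product of these factors.*

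*(b) Let $F$ be a field of radius $a$ in a class with lowest dimension $\Delta$. Let $|F|_a$ be the sum of the bounds of (a) for its terms, stopped at scale $a$. Suppose that the other points are at distances between $a^{1+\gamma}$ and $a^3$ from it, for a fixed $\gamma>0$. Then $F$ may be treated in (a) as one point of size $|F|_b=|F|_a(a/b)^{\Delta-\eta}$.*

*Suppose moreover that the lowest monomial is unique, and that $O$ is an operator of exact order $\Delta$ in the class. Then there is a number $c_F$, independent of the other points, such that $F-c_FO$ obeys the same bound with the next dimension in place of $\Delta$. This subtraction may be iterated.*

*(c) Let $y_i=[r_jx_i]$, with the $x_i$ in a compact set of distinct points, and let the $O_i$ have exact order. Then $\langle X\rangle^{\mathbf H}/\prod_i\zeta_j(O_i)$ is bounded and analytic in $\mathbf H$, and its increments are bounded by the right side of (4.4). In particular it is within $O(\delta_0)$ of its free value.*

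*Proof.* Let $F_j^S$ be the source of a subset $S$ of the operators. Suppose that $S=S_1\cup S_2$, with the two parts at distance $D>100r_{j+1}$. By (4.3), the error $\epsilon_j=\|F^S_j-F^{S_1}_jF^{S_2}_j\|$ satisfies
$$
\epsilon_{j+1}\le C\epsilon_j+Ce^{-cD/r_j}\|F_j^{S_1}\|\,\|F_j^{S_2}\|.
$$
The proposed bounds for the two parts change by bounded factors at each step, whereas $e^{-cD/r_j}$ grows faster than geometrically. So $\epsilon_j$ is at most $Ce^{-c'D/r_j}$ times the product of those bounds.

We now argue by induction on $|S|$. Sources multiply until their clusters merge. Merging, including the removal of the twists, takes a bounded number of steps. After that Proposition 4.4 applies to the merged cluster. This proves (a).

For (b), separate $F$ from the other points at scale $a$. The error is $e^{-ca^\gamma}$, and the later steps amplify it only by a power of $a$. Mark all the terms of $F$ at $x$, inserting the operator $1$ there if necessary, and add up their sources. The construction is covariant, so the sum is a source in the class of $F$. Apply Proposition 4.4 to it. The number $c_F$ is chosen to make the difference of higher order.

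For (c), the normalized one-point sources satisfy (4.4). The corrections to factorization at step $i<j$ are analytic and of relative size $e^{-cr_j/r_i}$. Merging takes a bounded number of analytic steps. Afterwards $H_i$ acts only on the non-constant part of the source, which is $O(\vartheta^{i-j})$. ∎

We decrease $\delta_0$ so that the finitely many free correlations used below remain non-degenerate in (c). For instance, $|\langle O(0)O(y)\rangle|\asymp|O|_{|y|}^2$ for each operator listed at the end of Section 4.3.

## 5 The current and the choice of the critical temperature

Fix a smooth radial function $\chi$, equal to $1$ on the unit disc and to $0$ outside the disc of radius $2$. Define a smoothed version of $\frac1{2\pi i}\oint dz$ by
$$
\oint_{\rho,x}\varphi(z)F(z)=-\frac1\pi\sum_z\bar\partial\big[\chi((z-x)/\rho)\big]\,\varphi(z)F(z).
$$
We omit $x$ when it is the position of the operator acted on. The *charge* is $Q_\rho=\oint_\rho J$.

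In Sections 5.1 and 5.2, $H_0,\dots,H_N$ is a trajectory with $\|H_j\|\le\delta_0$, and $\ell=100r_N$. The parameters may be complex.

### 5.1 Conservation of the current

**Lemma 5.1.** *For $r\le\ell$,*
$$
|\bar\partial J|_r\le C\,r^{-1}|J|_r\,\big(r^{-1+2\eta}+(r/\ell)^{1-2\eta}\big).
$$
*On an infinite trajectory, $|\bar\partial J|_r\le Cr^{-3+3\eta}$.*

*Proof.* The operator $\bar\partial J$ belongs to the class in the first row of the table. Hence $\bar\partial J=aO'+F$, where $F$ has order at least $3$.

Let $R=\ell/K$, with $K$ a large constant. Let $\varphi\ge0$ be a smooth bump of width comparable to $R$, supported at distance comparable to $R$ from the origin. Summation by parts gives
$$
\sum_z\varphi(z)\langle\bar\partial J(z)\,O'(0)\rangle_\ell=-\sum_z\bar\partial\varphi(z)\langle J(z)\,O'(0)\rangle_\ell.
$$
By Proposition 4.5(a), the right side is $O(R|J|_R|O'|_R)$, and the contribution of $F$ to the left side is smaller. By Proposition 4.5(c) and (4.6), the contribution of $aO'$ has modulus at least $c|a|R^2|O'|_R^2$.

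Thus $|a|\,|O'|_R\le C|J|_R/R$. Both $O'$ and $J$ have exact order $1$, so for $r\le R$,
$$
|a|\,|O'|_r\le Cr^{-1}|J|_r\,(r/R)^{1-2\eta}.
$$
Adding $|F|_r\le Cr^{-3+\eta}$ gives the first claim. Letting $N\to\infty$ gives the second. ∎

### 5.2 An invariant of the flow

For $\varphi\in\{\psi,\bar\psi\}$ and $R=r_j$, define
$$
q_j(\varphi)=\frac{\langle Q_{R/4}\,\varphi^1(0)\,\varphi^2(R)\rangle^{\mathbf H}}{\langle\varphi^2(0)\,\varphi^2(R)\rangle^{\mathbf H}},\qquad I_j=\frac{q_j(\bar\psi)}{q_j(\psi)}.
$$
By (2.1) and Proposition 4.5(c), $|q_j(\psi)|\asymp R|J|_R$ for large $j$. The normalizations $\zeta_j$ all cancel in $I_j$, those of $\varphi^1$ and $\varphi^2$ by exchange symmetry. So $I_j$ is a bounded analytic function of $\mathbf H$ that satisfies the bound (4.4).

**Lemma 5.2.** *For some $\vartheta<1$, and for $j$ and $N-j$ large, $|I_{j+1}-I_j|\le C(\vartheta^j+\vartheta^{N-j})$.*

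*Proof.* By (4.6) we may work on the torus. Put $\rho=R^{1/2}$. The difference $Q_{R/4}-Q_\rho$ is a sum of $\bar\partial J(z)$ over $\rho\le|z|\le R/2$, with bounded coefficients. For $|z|\asymp a$, Proposition 4.5(a) gives
$$
|\langle\bar\partial J(z)\,\varphi^1(0)\,\varphi^2(R)\rangle|\le C\,|\bar\partial J|_a\,(R/a)^{2\eta}\,|\varphi|_R^2.
$$
Sum over $z$ using Lemma 5.1. Replacing $Q_{R/4}$ by $Q_\rho$ then changes $q_j(\varphi)$ by at most
$$
CR|J|_R\,\big(R^{-1/2+C\eta}+(R/\ell)^{1-2\eta}\big).
$$

By the third row of the table and Proposition 4.5(b), $Q_\rho\varphi^1$ equals a multiple of $\varphi^2$, up to a relative error $R^{-1/2+C\eta}$. This multiple does not depend on the position of the other point. The same argument applies to $q_{j+1}$ with the same $\rho$, and the claim follows. ∎

Let $\mathbf H^{\rm lin}$ be the solution of the linearized flow generated by the bare potential $\mathfrak h^{-4}\sum_w{:}J(w)\bar J(w){:}$, where $\bar J=\bar\psi^1\bar\psi^2$. By Lemma 4.3 it is bounded, with $\nu\equiv0$ and $u\equiv1$.

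**Lemma 5.3.** *As $j\to\infty$, the free value $I_j^0$ tends to zero. The derivative of $I_j$ at $\mathbf H=0$ in the direction $\mathbf H^{\rm lin}$ tends to a real number $c_*\ne0$.*

The proof is a first-order computation, given in Appendix B.

### 5.3 Choice of the temperature

**Proposition 5.4.** *For every sufficiently small $\delta>0$ there are $\lambda_0>0$ and an analytic function $\beta_c(\lambda)$ on $|\lambda|<\lambda_0$, real for real $\lambda$, such that the trajectory at $\beta_c(\lambda)$ satisfies $\|H_j\|\le C\delta$ for all $j$.*

*Proof.* We first prove an a priori bound on the marginal coupling. Suppose that $\|H_0\|\le C\delta$, and that $|\nu_j|,|u_j|\le\delta$ for $j\le N$. We claim that $|u_N|\le\delta/2$.

By Lemma 4.3, $\|H_j\|\le C\delta$ for $j\le N$. Solve the equation for $\nu$ backwards and the equation for $H^\perp$ forwards. For $i,j\le N$ this gives
$$
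\|H_i-u_jH_i^{\rm lin}\|\le C\delta^2(1+|i-j|)+C\delta\,(2^{-i}+2^{-(N-i)}).
$$
Expand $I_j$ to first order in $\mathbf H$, using (4.4) and Lemma 5.3. After enlarging $\vartheta<1$,
$$
I_j=I_j^0+(c_*+o(1))\,u_j+O(\delta^2+\vartheta^j+\vartheta^{N-j}),\tag{5.1}
$$
where $o(1)\to0$ as $j\to\infty$.

Choose $n\asymp\log(1/\delta)$ with $\vartheta^n\le\delta^2$. If $N>2n$, apply Lemma 5.2 to both $I$ and $I^0$. Then (5.1) gives $|u_{N-n}-u_n|=o(\delta)$ as $\delta\to0$. The first and last $n$ steps change $u$ by $O(n\delta^2)$, which also covers the case $N\le2n$. Finally $u_0=O(\lambda)$, because the potential is quadratic when $\lambda=0$. The claim follows for $\delta$ and then $\lambda_0$ small.

At $\lambda=0$ and $t=t_c$ we have $\partial_\beta\nu_0\neq0$, since $\sum E_e$ has a nonzero mass term. So $\nu_0$ maps a neighborhood $\mathcal D_0$ of $\beta_c(0)$ biholomorphically onto the disc $\{|\nu|<\delta\}$. Let $\mathcal D_N$ be the subset of $\mathcal D_0$ where $|\nu_j|<\delta$ for all $j\le N$.

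Assume inductively that $\nu_N$ maps $\mathcal D_N$ biholomorphically onto the same disc, and that $|u_j|\le\delta$ on $\mathcal D_N$ for $j\le N$. The a priori bound gives $|u_{N+1}|\le\delta$. Since $\nu_{N+1}=L\nu_N+O(\delta^2)$, Rouché's theorem shows that $\nu_{N+1}$ takes each value in the disc exactly once, at a point where $|\nu_N|<2\delta/L$. This completes the induction.

By the Schwarz lemma, the sets $\mathcal D_N$ shrink geometrically to a point $\beta_c(\lambda)$. It is the uniform limit of the zeros of $\nu_N$, which are analytic in $\lambda$. It is real for real $\lambda$ by uniqueness. ∎

From now on $\beta=\beta_c(\lambda)$. The thermodynamic limit exists by (4.6). By Lemma 5.2, $I_j$ converges to a limit $I_\infty(\lambda)$, analytic in $\lambda$.

## 6 Ward identities and proof of Theorem 1.1

In this section $\lambda$ is real. For a basic observable $O$, put $G_O(y)=\langle O(0)O(y)\rangle$. By Proposition 4.5(c), $G_O(y)$ is positive and comparable to $|O|^2_{|y|}$ for large $y$. It therefore lies between $|y|^{-2\Delta_O^0\pm C\eta}$.

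**Lemma 6.1.** *Every forward difference $\nabla O$ has order at least $\Delta_O^0+1$, and $\partial O$ has exact order $\Delta_O^0+1$.*

*Proof.* A difference of $O$ is an operator with the same twist. By the table, its components of nonzero spin have order at least $\Delta^0_O+1$. Its component of spin zero is $cO$ plus a term of that order; for $\varepsilon^+$ we use here that it has mean zero. Consequently $G_O(y-e)=(1+c+o(1))G_O(y)$, where $e$ is the direction of the difference. The polynomial bounds on $G_O$ force $c=0$.

If $\partial O$ had higher order, so would its conjugate $\bar\partial O$. Then $\log G_O$ would converge along the even points of an axis, contradicting the decay of $G_O$. ∎

### 6.1 The stress tensor

Let $X=\prod_iO_i(y_i)$ with $y_i=[Rx_i]$, and put $\mathcal N=\prod_i|O_i|_R$. Each $O_i$ is a basic observable or $J$. We use the auxiliary lengths
$$
D=R^{1+\gamma_1},\qquad\rho=R^{1-\gamma_1},\qquad s=\rho R^{-\gamma_2},
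$$
where $\eta\ll\gamma_1\ll\gamma_2\ll1$ are absolute constants.

The *natural size* of an expression is $\mathcal N$, times $R^{-1}$ for each additional $J$ or derivative, times $R$ for each contour integration or power of a position. We write $\approx$ if two expressions, inserted in $X$, differ by $O(R^{-c})$ times their natural size.

At most four additional currents occur, at distances between $s$ and $CD$ from the other points. So Proposition 4.5(a) exceeds the natural size by at most $(D/s)^CR^{C\eta}$, with $C$ independent of the number of points in $X$. This gives two rules.

**(R1)** Cauchy's theorem holds up to $\approx$ for the smoothed contour integrals of currents. Indeed, a deformation changes the test function by $\bar\partial$-derivatives of smooth functions, up to discretization errors of relative order $s^{-2}$. Summation by parts replaces one $J$ by $\bar\partial J$. By Lemma 5.1 this gains $R^{-1+C\eta}$, which beats $(D/s)^C$.

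**(R2)** A gain of $(s/\rho)^{1/2}$ beats any of the powers of $D/\rho$ that occur. A gain of $\rho/R$ or $R/D$ beats $R^{C\eta}$.

For $n\ge-1$ define the fields
$$
(JJ)_n(z)=\oint_{s,z}(w-z)^nJ(w)J(z).
$$
They have spin $1-n$, are even in each layer and under exchange, and have size $s^{n-1}R^{C\eta}$ at scale $s$.

Let $k_s=\langle(JJ)_1\rangle$. Proposition 4.5(c) gives $|k_s|\ge cs^{-C\eta}$. Lemma 5.1 gives $|k_{s'}-k_s|\le Cs^{-1+C\eta}$ for $s\le s'\le2s$. Hence $k_s$ converges, at a power rate, to some $k\ne0$. Define
$$
T=\frac{(JJ)_{-1}}{2k},\qquad\mathcal L_nO=\oint_\rho z^{n+1}T(z)\,O(0).
$$
By the table and Proposition 4.5(b), at a distance $b\ge\rho$ and up to factors $R^{C\eta}$,
$$
|T|_b\le b^{-2},\qquad|(JJ)_0|_b\le b^{-1}(s/b),\qquad|(JJ)_1-k_s|_b\le s/b.\tag{6.1}
$$

**Lemma 6.2.** *For $O\in\{P,\varepsilon^+,\varepsilon^-\}$ there is a number $q_O$, independent of $R$, such that $Q_\rho Q_sO\approx q_OO$.*

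*Proof.* By (R1) we may replace $Q_s$ by $Q_{\rho/8}$. The resulting field has radius $2\rho$ and lies in the class of $O$. By Proposition 4.5(b) it is $\approx q(\rho)O$, except that for $\varepsilon^+$ its mean must first be subtracted.

To estimate this mean, move the outer contour to infinity. The field $Q_{\rho/8}\varepsilon^+$ is odd in both layers, so it has order at least $1$, and the contribution at infinity vanishes. By Lemma 5.1 the error is $O(\rho^{-2+C\eta})$, which is negligible.

Testing against $O(R)$ and using (R1), we get $|q(\rho')-q(\rho)|\le C\rho^{-c}$ for $\rho\le\rho'\le2\rho$. So $q(\rho)$ converges at a power rate. ∎

**Lemma 6.3.** *For every basic observable $O$,*
$$
\mathcal L_1O\approx0,\qquad\mathcal L_0O\approx h_OO,\qquad\mathcal L_{-1}O\approx c_O\,\partial O,
$$
*where $c_O=c_O(R)$ does not depend on $X$, and*
$$
h_\sigma=h_\tau=\frac1{16},\qquad h_O=\frac{q_O}{2k}\quad\text{for }O=P,\varepsilon^\pm.
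$$
*Moreover, $\mathcal L_{-1}J\approx\oint_\rho z^{-2}J(z)$.*

*Proof.* The fields $\mathcal L_{\pm1}O$ have spin $\mp1$. By the table, the lowest dimension in their classes is $\Delta_O^0+1$, it is attained once, and the next is at least $\Delta^0_O+2$. The statements about them follow from (6.1), Proposition 4.5(b) and Lemma 6.1.

For the other statements, let $a=\frac12$ if $O$ is $\sigma$ or $\tau$, so that $J$ changes sign around it. Let $a=0$ otherwise. Then
$$
\Xi_n(z,w)=z^{n+1}\Big(\frac wz\Big)^a\,\frac{J(w)J(z)}{w-z}\,O(0)
$$
is single valued in both variables. Superscripts on $\oint$ will indicate the variable of integration.

Write the $w$-contour around $z$ as the difference of a large and a small contour around $0$. In the first of these terms, shrink the $z$-contour. By (R1),
$$
\oint^z_{\rho,0}\oint^w_{s,z}\Xi_n\ \approx\ \oint^w_{4\rho,0}\oint^z_{s,0}\Xi_n-\oint^z_{\rho,0}\oint^w_{s,0}\Xi_n.\tag{6.2}
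$$

Take $n=0$, and expand $(w/z)^a$ to second order about $w=z$. By (6.1) and (R2), the left side is
$$
\approx2k\,\mathcal L_0O+\tfrac12k\,a(a-1)\,O.
$$

On the right side, the lowest dimension compatible with the twists and parities of $JO$ is at least $\Delta_O^0$. By Proposition 4.5(a), an inner integral of $z^pJ(z)O(0)$ with $p>0$ therefore gains $(s/\rho)^p$ and is negligible.

If $a=\frac12$, both terms on the right are of this kind, with $p=\frac12$. Hence $2kh_O=k/8$.

If $a=0$, the first term is of this kind with $p=1$. In the second term, $1/(w-z)=-1/z+O(s/\rho^2)$. The right side is then $\approx Q_\rho Q_sO\approx q_OO$.

Finally take $O=J$, $a=0$ and $n=-1$. The left side of (6.2) is $2k\mathcal L_{-1}J$. On the right, expand $1/(w-z)$ in the variable of the inner contour. By (6.1) only $(JJ)_1\approx k$ survives, and each of the two terms contributes $k\oint_\rho z^{-2}J(z)$. ∎

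**Proposition 6.4.** *For every product $X$ of basic observables and for $v(z)=1,z,z^2$,*
$$
\sum_i\big(v(y_i)\,\partial_i+h_{O_i}v'(y_i)\big)\langle X\rangle\approx0.\tag{6.3}
$$

*Proof.* By (R1),
$$
\oint_{D,0}v\,\langle TX\rangle\approx\sum_i\oint_{\rho,y_i}v\,\langle TX\rangle.
$$
The state is invariant under quarter turns. So for $v=z^{n+1}$, the left side depends only on one spin component of $X$, regarded as a field of radius $CR$ at the origin.

For $n=\pm1$ this component has spin $\pm1$, and hence order at least $2$. For $n=0$ it is a constant plus a field of order at least $1$, and the constant does not contribute because $\langle T\rangle=0$. By (6.1) and Proposition 4.5(b), the left side gains at least $R/D$ on its natural size in each case. So it is $\approx0$.

Expanding $v$ about $y_i$ and using Lemma 6.3 gives (6.3), with $c_{O_i}\partial_i$ in place of $\partial_i$.

It remains to show that $c_O=1+O(R^{-c})$. Apply the same argument with $v=1$ to $X=O(y_1)O(y_2)J(y_3)J(y_4)$. Sum against $\varphi(y/R)$, where $\varphi$ is smooth and supported in a small neighborhood of four distinct points. By Taylor expansion of $\varphi$, the field $\oint_\rho z^{-2}J$ may be replaced in this sum by $\partial J$, with relative error $R^{C\eta}\rho/R$. We obtain
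$$
\sum_y\varphi(y/R)\,\big[c_O(\partial_1+\partial_2)+\partial_3+\partial_4\big]\langle X\rangle=O(R^{7-c}\mathcal N).
$$
By translation invariance and summation by parts, the same sum with $c_O$ replaced by $1$ is $O(R^5\mathcal N)$.

By the last fact in Section 2.2 and Proposition 4.5(c), we can choose $\varphi$ so that $\sum_y\varphi\,(\partial_3+\partial_4)\langle X\rangle$ has modulus at least $cR^7\mathcal N$. Subtracting the two identities proves the claim. ∎

### 6.2 The scaling limit

Since $\langle X\rangle$ is real, (6.3) can be conjugated. Apply (6.3) with $v=z$ to $G_O$ and take the imaginary part. The angular derivative of $G_O$ is then $\approx\pm4\operatorname{Im}h_O\cdot G_O$. Summing against a radial test function and using $G_O>0$ shows that $h_O$ is real.

Put $\Delta_O=2h_O$ and $\Delta_X=\sum_i\Delta_{O_i}$. The real part of (6.3) with $v=z$ is the dilation identity
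$$
\Big(\sum_iy_i\cdot\nabla_i+\Delta_X\Big)\langle X\rangle=O(R^{-c}\mathcal N),\tag{6.4}
$$
where $\nabla_i$ is the symmetric lattice gradient.

By Lemma 6.1, moving one point by one lattice step changes $\langle X\rangle$ by $O(R^{-1+C\eta}\mathcal N)$. We may therefore average each point against a smooth bump of width $R^{1/2}$, at a cost $O(R^{-1/2+C\eta}\mathcal N)$. The average is a smooth function of the positions. By summation by parts it satisfies (6.4) with true derivatives. Integrating along a dilation gives, for $R\le R'\le2R$,
$$
\Big|(R'/R)^{\Delta_X}\big\langle\textstyle\prod_iO_i([R'x_i])\big\rangle-\big\langle\prod_iO_i([Rx_i])\big\rangle\Big|\le CR^{-c}\mathcal N.\tag{6.5}
$$

For $X=OO$, the quantity $\mathcal N$ is comparable to the correlation itself. So (6.5) shows that $R^{2\Delta_O}G_O([Rx])$ converges to a positive limit, and consequently $|O|_R\asymp R^{-\Delta_O}$.

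For general $X$ we now know that $\mathcal N\asymp R^{-\Delta_X}$. Then (6.5) gives convergence with error $O(R^{-c})$, locally uniformly. Together with the bound on differences, this makes the limit $\Gamma$ continuous.

Test (6.3) against smooth functions and let $R\to\infty$. The limit satisfies the three identities and their conjugates in the sense of distributions. They are the infinitesimal form of Möbius covariance. The Möbius maps that are finite at the $x_i$ form a connected set, so item 2 of the theorem follows. In particular the two-point limit is a positive multiple of $|x-y|^{-2\Delta_O}$, and this fixes $Z_O$. We have proved items 1 and 2, with
$$
\Delta_\sigma=\Delta_\tau=\frac18,\qquad\Delta_O=\frac{q_O}k\quad\text{for }O=P,\varepsilon^\pm.\tag{6.6}
$$

For complex $\lambda$, Proposition 4.5(c) shows that $G_{\varepsilon^+}(R)$ does not vanish and that its modulus lies between $R^{-2\pm C\eta}$. The functions $-\log G_{\varepsilon^+}(R)/(2\log R)$ thus form a normal family in $\lambda$. They converge for real $\lambda$, so by Vitali's theorem $\Delta_+=\Delta_{\varepsilon^+}$ is analytic.

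### 6.3 The polarization exponent

By (6.6), $q_O\ne0$ for $O=P,\varepsilon^+$. Define the fields
$$
O^{(\pm)}=O\pm q_O^{-1/2}\,Q_sO.
$$
By (R1) and Lemma 6.2, $Q_\rho O^{(\pm)}\approx\pm q_O^{1/2}\,O^{(\pm)}$.

Consider the eight products $Y=P^{(\pm)}(y_1)\,P^{(\pm)}(y_2)\,\varepsilon^{+(\pm)}(y_3)$. Both layers have the same twists, so $J$ is single valued. By (R1), the sum of the three charges is $\approx\langle Q_DY\rangle$. Only the part of $Y$ that is odd in both layers contributes to the latter. That part has order at least $1$, so we gain $R/D$. Therefore
$$
\big(\pm q_P^{1/2}\pm q_P^{1/2}\pm q_{\varepsilon^+}^{1/2}\big)\langle Y\rangle=O(R^{-c}\mathcal N).
$$

The average of the eight correlations $\langle Y\rangle$ is $\langle PP\varepsilon^+\rangle$. By Section 2.2 and Proposition 4.5(c), its modulus is at least $c\mathcal N$ for a suitable configuration. So one of the eight prefactors vanishes. Since $q_{\varepsilon^+}\ne0$, this means $q_{\varepsilon^+}=4q_P$. By (6.6), $\Delta_P=\Delta_+/4$.

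### 6.4 Universality

The constants $L,\mathfrak h,r_0,\delta$ do not depend on $V$. Consider two real critical trajectories $\mathbf H,\mathbf H'$, possibly for different interactions, with the same value of $\operatorname{Re}I_\infty$. We claim that
$$
d:=\limsup_{j\to\infty}\|H_j-H_j'\|=0.
$$

The remainders in Lemma 4.3 have Lipschitz constant $O(\delta)$. Solve again for $\nu$ backwards and for $H^\perp$ forwards. For fixed $i-j$ and $j\to\infty$,
$$
H_i-H_i'=(u_j-u_j')\,H_i^{\rm lin}+O\big(\delta d\,(1+|i-j|)\big)+o(1).
$$
By (4.4) and Cauchy's estimate, the differential of $I_j$ along the segment from $\mathbf H$ to $\mathbf H'$ differs from its value at $0$ by $O(\delta)$, in the weighted norm appearing in (4.4). Lemma 5.3 then gives
$$
\operatorname{Re}(I_j-I_j')=c_*(u_j-u_j')+O(\delta d)+o(1).
$$
The left side tends to zero. Hence $d\le C\delta d$, and so $d=0$.

By Proposition 4.5(c), the normalized correlations of the two models have the same asymptotics. The $\zeta_j$ are real, and by continuity in $\lambda$ they have the same signs as in the free theory. Thus the two models have the same dimensions and the same functions $\Gamma$.

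For the Ashkin–Teller model, the quartic part of the bare potential is, at first order, $4\beta\lambda t^2\sum_eE^1_eE^2_e$. Each $E_e$ has a nonzero mass term, so $\partial_\lambda u_0\ne0$ at $\lambda=0$. By Lemma 5.3, $\operatorname{Re}I_\infty$ has the nonzero derivative $c_*\partial_\lambda u_0$ there. Its values therefore cover a neighborhood of zero. For any $V$ we have $I_\infty\to0$ as $\lambda\to0$, and item 3 follows.

It remains to identify $\Delta_{\varepsilon^-}$. We use the following result [BFM, Section 1 and Theorem 1.1], which builds on [Ma1]. In the weakly coupled Ashkin–Teller model, the truncated energy and crossover correlations decay faster than any power at all temperatures but one. At that temperature they decay like $|x|^{-2x_\pm}$, and $x_+x_-=1$.

The observables of [BFM] are $\varepsilon^\pm/2$ plus components of nonzero spin, which have order at least $2$. By item 1, their correlations decay like $|x|^{-2\Delta_{\varepsilon^\pm}}$ at $\beta_c$. So $\beta_c$ is the critical point of [BFM], and $\Delta_{\varepsilon^\pm}=x_\pm$. By item 3, $\Delta_{\varepsilon^-}=1/\Delta_+$ for every $V$. This completes the proof of Theorem 1.1. ∎

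## Appendix A. Removal of the twists

**Lemma A.1.** *Suppose that the twist points are even in number in each layer, are at mutual distances at least $30r$, and lie in a disc of radius $Kr$. For $\|H\|\le\delta_0$ there is a linear map $F\mapsto\hat F$, analytic in $H$, such that*
$$
\omega^{\rm twisted}(Fe^H)=\omega^{\rm untwisted}(\hat Fe^H).
$$
*The weak norm of $\hat F$ is at most $C_K\|F\|$. The map acts within distance $CKr$ of the twist points, up to exponentially decaying tails. No further smallness of $\delta_0$ is required.*

*Proof.* Put $\rho=2Kr$. Center the discs below at the first twist point, and place the cuts in $B(\rho)$. Let $\Omega=B(10\rho)$. During the proof we use all of $B(6\rho)$ as the set of roots. This changes the norms by a factor $C_K$ and by an arbitrarily small change of $\mathfrak h$.

*Step 1: isolating the twisted region.* Let $H^{\rm out}$ consist of the terms of the untwisted potential whose legs all lie outside $B(6\rho)$. Absorb $e^{H-H^{\rm out}}$ into $F$. With weights slightly smaller than those of (3.1), but larger than the weak ones, this costs a factor $C_K$.

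*Step 2: emptying the inner disc.* Apply Lemma 4.1 with $W=\chi A_\Omega^{-1}\mathbf 1_{B(3\rho)}$, where $\chi=1$ on $B(4\rho)$ and $\chi=0$ outside $B(5\rho)$. Then $\Pi$ moves all legs out of $B(3\rho)$ and leaves the others unchanged. Neither $\Pi$ nor $\mathsf C$ acts on $H^{\rm out}$, so no cluster expansion is needed.

On the span of the legs, $A_\Omega^{-1}$ is the sum of two parts. The first is the free propagator cut off at distance $r/4$, of norm at most $Cr$. The second is, by Proposition 2.1, a kernel of size $C_K/r$ that is smooth on scale $r$. It can be approximated in operator norm, to any accuracy, by operators whose rank is bounded independently of $r$. The same holds for $\Pi$ restricted to $B(3\rho)$.

Thus $\mathsf C$ is a covariance with an absolute Gram bound plus one of bounded rank, and $\Pi\mathbf 1_{B(3\rho)}$ is a small operator plus one of bounded rank. By antisymmetry, an operator of rank $m$ acts on at most $m$ legs of a monomial with $n$ legs. It therefore costs only $C_Kn^m$, which the passage to the weight $\mathfrak h/2$ absorbs.

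*Step 3: replacing the cuts.* The twisted integral is the untwisted one with an insertion $e^Y$, where $Y$ is a quadratic form supported on the cuts. Apply Lemma 4.1 again, with the untwisted $A_\Omega$ and a cutoff $\chi_1$ that varies between the radii $2\rho$ and $5\rho/2$. This acts only on $e^Y$.

The step acts on polynomials Wick ordered with respect to $-A_\Omega^{-1}$ by $f\mapsto\Pi f$. Since $e^Y$ is Gaussian, the result is $\langle e^Y\rangle_\Omega$ times the Wick exponential of a quadratic form. Up to sign, the kernel of this form is
$$
[A,\chi_1]\,\big(A_{\Omega,\rm twisted}^{-1}-A_{\Omega,\rm untwisted}^{-1}\big)\,[A,\chi_1]^{T}.
$$
By Proposition 2.1 this kernel is smooth on scale $\rho$, so the Wick exponential has norm at most $C_K$. The prefactor is a product of spin correlations in $\Omega$. It is at most $C_Kr^{-n/8}$, where $n$ is the number of inserted spins, and this matches the twist factors in the norm of $F$.

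*Step 4.* Multiply by $e^{H^{\rm out}-H}$, now with the untwisted $H$, to restore the potential. ∎

## Appendix B. Proof of Lemma 5.3

Let $R=r_j$ and $\chi_R=\chi(4\,\cdot/R)$. By (2.1) and Wick's rule, the free values are $q_j(\psi)=-c_\psi+o(1)$ and $q_j(\bar\psi)=O(1/R)$. Hence $I_j^0\to0$.

The steps of Section 4 are exact identities. So, up to an error $O(\vartheta^j)$ from the initial step, the required derivative is given by first-order perturbation theory in the bare potential $\mathfrak h^{-4}\sum_w{:}J\bar J{:}(w)$.

The first-order corrections to the denominator of $q_j(\bar\psi)$ and to $q_j(\psi)$ are of relative order at most $\log R$. They multiply $q_j(\bar\psi)=O(1/R)$, so they can be ignored. We need only
$$
\sum_w\big\langle Q_{R/4}\,\bar\psi^1(0)\,\bar\psi^2(R)\,{:}J(w)\bar J(w){:}\big\rangle_0.
$$

The pairings that contain a mixed propagator $\langle\psi\bar\psi\rangle_0$ contain at least two of them. By (2.1) they add up to $O(R^{-2}\log R)$. The remaining pairing is
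$$
\sum_w\langle Q_{R/4}J(w)\rangle_0\,\langle\bar J(w)\,\bar\psi^1(0)\,\bar\psi^2(R)\rangle_0.
$$

We have $\langle J(z)J(w)\rangle_0\sim-c_\psi^2/(z-w)^2$. The sum over $z$ near $w$ becomes a principal value, because this function has spin $2$. Differentiating the identity $-\frac1\pi\int\bar\partial\chi_R(z)\,(z-w)^{-1}d^2z=\chi_R(w)$ gives
$$
\langle Q_{R/4}J(w)\rangle_0\sim-c_\psi^2\,\partial\chi_R(w).
$$
The pairing is therefore asymptotic to
$$
|c_\psi|^4\int\frac{\partial\chi_R(w)}{\bar w\,(\bar w-R)}\,d^2w=\frac{\pi|c_\psi|^4}R.
$$
Dividing by $\langle\bar\psi^2(0)\bar\psi^2(R)\rangle_0\sim-\bar c_\psi/R$ and by $q_j(\psi)\to-c_\psi$, we obtain
$$
c_*=\pi|c_\psi|^2\,\mathfrak h^{-4}.\qquad∎
$$
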